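\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\sv}{\mathsf v}
\newcommand{\av}[1]{\langle #1\rangle}

\title[A short proof of the inviscid limit to BV solutions]{A short proof of the inviscid limit from Navier--Stokes to BV solutions of the barotropic Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

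\begin{abstract}
Chen, Kang and Vasseur proved that small $BV$ solutions of the one-dimensional barotropic Euler equations are inviscid limits of the compressible Navier--Stokes equations, and that they are stable among such limits.

We give a short proof of both statements. From the hyperbolic theory it takes the solution of the Riemann problem, Glimm's interaction estimate, and the uniqueness of small $BV$ solutions. All viscous estimates are proved here, including the contraction estimate for large perturbations of a shock. The proof needs no compensated compactness, no non-physical fronts, no bound on the number of interactions, and no interaction estimates between viscous waves. It applies to a larger class of viscosity coefficients, which contains the constant ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A barotropic gas on the line, with density $\rho$, velocity $u$ and pressure $\rho^\gamma$, $\gamma>1$, is described by the Euler equations
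\begin{equation}\label{Euler}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+\rho^\gamma)_x=0 .
\end{equation}
Since shocks form in finite time, one works with weak solutions $U=(\rho,\rho u)$. Such a solution is called entropic if
\begin{equation}\label{entropy}
\partial_t\eta(U)+\partial_x\big((\eta(U)+\rho^\gamma)u\big)\le0,\qquad \eta(U)=\frac{\rho u^2}{2}+\frac{\rho^\gamma}{\gamma-1}.
\end{equation}
The physical reason for \eqref{entropy} is that \eqref{Euler} should be the limit, as $\nu\to0$, of the Navier--Stokes equations
\begin{equation}\label{NS}
\rho^\nu_t+(\rho^\nu u^\nu)_x=0,\qquad
(\rho^\nu u^\nu)_t+\big(\rho^\nu (u^\nu)^2+(\rho^\nu)^\gamma\big)_x=\nu\big(\mu(\rho^\nu)u^\nu_x\big)_x .
\end{equation}

For data of small total variation, global entropic solutions were constructed by Glimm \cite{Glimm}. They are unique among entropic solutions of small variation \cite{CKrV}; see also \cite{Bressan,BDL,BG}. Bianchini and Bressan \cite{BB} obtained them as limits of an artificial viscosity, by means of uniform $BV$ bounds which are not available for \eqref{NS}. For constant $\mu$, Chen and Perepelitsa \cite{CP} proved by compensated compactness that solutions of \eqref{NS} converge along subsequences to finite-energy solutions of \eqref{Euler}. Their method does not identify the limit.

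The identification is due to Chen, Kang and Vasseur \cite{CKV}. Their proof combines a front tracking algorithm with three Riemann solvers, a superposition of shifted viscous waves, the shock estimates of Kang and Vasseur \cite{KV1,KV2,KV3}, and compensated compactness. Meng and Vasseur \cite{MeV} recently modified that front tracking construction to treat outflow boundaries and viscosities that vanish at the vacuum. We do not consider these two extensions. Both \cite{CKV} and \cite{MeV} require $\mu$ to grow at least like $\rho^{\gamma-1}$. For constant $\mu$, recent works treat the inviscid limit for two interacting shocks \cite{LWW}, and the large-time stability of a weak viscous shock under large perturbations at fixed $\nu$ \cite{ZZ}.

\vskip0.2cm
The purpose of this paper is to prove the following in a few pages.

\vskip0.2cm
\emph{Small $BV$ solutions of \eqref{Euler} are the inviscid limits of \eqref{NS}, and they are stable among inviscid limits. This holds for all the viscosities of \cite{CKV}, and also for constant viscosity.}

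\vskip0.2cm
To our knowledge the case of constant viscosity is new. No estimate from \cite{CKV,CP,KV1,KV2,KV3} is assumed. The ideas that we borrow from these papers are listed in Section \ref{sec:idea}.

\section{Precise statement of the results}

We assume that $\gamma>1$, that $\mu$ is locally Lipschitz on $(0,\infty)$ (as is implicit in \cite{CKV}), and that
\begin{equation}\label{hypmu}
C_1(1+\rho^\alpha)\le\mu(\rho)\le C_2(1+\rho^\alpha)\qquad\text{for some }0\le\alpha\le\gamma\text{ and }C_1,C_2>0 .
\end{equation}
In \cite{CKV} it is assumed in addition that $\alpha\ge\gamma-1$, with equality if $\gamma\le5/3$.

For a function $\Phi$ we write $\Phi(A|B)=\Phi(A)-\Phi(B)-\nabla\Phi(B)\cdot(A-B)$. We will often use the identity
\begin{equation}\label{three}
\Phi(A|B')=\Phi(A|B)+\Phi(B|B')+\big(\nabla\Phi(B)-\nabla\Phi(B')\big)\cdot(A-B).
\end{equation}
The relative entropy is
\[
\eta(U|\bar U)=\frac{\rho(u-\bar u)^2}{2}+\frac{\rho^\gamma-\bar\rho^\gamma-\gamma\bar\rho^{\gamma-1}(\rho-\bar\rho)}{\gamma-1}.
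\]
Set $q=2\gamma/(\gamma+1)>1$. Then $|\rho u|^q=(\rho u^2)^{q/2}(\rho^\gamma)^{1-q/2}$. So, for $\bar U$ in a compact subset of $\{\bar\rho>0\}$,
\begin{equation}\label{coercive}
|U-\bar U|^q\le C\big(\eta(U|\bar U)+\eta(U|\bar U)^{q/2}\big).
\end{equation}

Fix $U_*=(\rho_*,\rho_*u_*)$ with $\rho_*>0$. The set of Euler initial values is
\[
E^0=\big\{U^0=(\rho^0,\rho^0u^0)\in L^\infty(\RR):\ \inf\rho^0>0,\ U^0-U_*\in L^1(\RR)\big\}.
\]
Following \cite{CKV}, a family of smooth initial values $U_0^\nu$ is \emph{adapted} to $U^0\in E^0$ if
\begin{equation}\label{adapted}
\lim_{\nu\to0}\int_\RR\Big(|U_0^\nu-U^0|+\eta(U_0^\nu|U^0)+\nu^2|\partial_x\phi(\rho_0^\nu)|^2\Big)dx=0,\qquad \phi'(\rho)=\frac{\mu(\rho)}{\rho^{3/2}} .
\end{equation}
The parameter $\nu$ may be restricted to a sequence. For example, the mollifications of $U^0$ at scale $\sqrt\nu$ are adapted, because their derivatives are $O(\nu^{-1/2})$ in $L^2$. By \eqref{three}, an adapted family satisfies
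\begin{equation}\label{initial}
\lim_{\nu\to0}\int_\RR\eta(U_0^\nu|\bar U)\,dx=\int_\RR\eta(U^0|\bar U)\,dx<\infty\qquad\text{for every }\bar U\in E^0 .
\end{equation}

As in \cite{CKV}, the solutions $U^\nu$ of \eqref{NS} are the global strong solutions constructed by Mellet and Vasseur \cite{MV}. We only use their regularity: for fixed $\nu$ and $T$,
\begin{equation}\label{regular}
\begin{gathered}
\rho^\nu-\rho_*\in L^\infty(0,T;H^1),\qquad 1/\rho^\nu\in L^\infty((0,T)\times\RR),\\
u^\nu-u_*\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2).
\end{gathered}
\end{equation}

The limit is identified by the following inviscid uniqueness theorem, which plays the same role in \cite{CKV}.

\begin{theorem}[Chen, Krupa and Vasseur \cite{CKrV}; see also \cite{BDL,BG}]\label{thm:unique}
There is $\eps_*>0$ such that, for each $U^0\in E^0$, at most one entropic solution $U\in C([0,\infty);L^1_\loc)$ of \eqref{Euler} satisfies $U(0)=U^0$ and
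\[
\sup_{t\ge0}\big(\TV(U(t))+\|U(t)-U_*\|_{L^\infty}\big)\le\eps_* .
\]
\end{theorem}

We call it the small $BV$ solution with initial value $U^0$. The main result is the following.

\begin{theorem}\label{th1}
Assume \eqref{hypmu}. For every $U_*$ there is $\eps>0$ with the following property. Let $U^0\in E^0$ satisfy $\TV(U^0)\le\eps$, and let $U^\nu$ solve \eqref{NS} with initial values adapted to $U^0$. Then, as $\nu\to0$, $U^\nu$ converges in $L^q_\loc([0,\infty)\times\RR)$ to the small $BV$ solution with initial value $U^0$.
\end{theorem}

For an arbitrary $U^0\in E^0$, solutions with adapted initial values are bounded in $L^q_\loc$, by the energy inequality, \eqref{coercive} and \eqref{initial}. Their weak limits along sequences $\nu\to0$ are called the \emph{inviscid limits} associated with $U^0$.

\begin{theorem}\label{th2}
Let $U^0$ be as in Theorem \ref{th1}, and let $U_n^0\in E^0$ satisfy
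\[
\lim_{n\to\infty}\int_\RR\big(|U_n^0-U^0|+\eta(U_n^0|U^0)\big)dx=0 .
\]
If $U_n$ is any inviscid limit associated with $U_n^0$, then $U_n$ converges in $L^q_\loc([0,\infty)\times\RR)$ to the small $BV$ solution with initial value $U^0$.
\end{theorem}

These two statements contain Theorems 2.1 and 2.2 of \cite{CKV}.

\section{Main idea of the proof}\label{sec:idea}

\subsection{The Lagrangian frame}
We drop the superscript $\nu$ when no confusion can arise, and write $r^\pm=\max(\pm r,0)$. Let $y$ be a mass coordinate, so that $y_x=\rho$ and $y_t=-\rho u$. Set
\[
v=\frac1\rho,\qquad p=p(v)=v^{-\gamma},\qquad b(p)=\frac{\mu(p^{1/\gamma})}{\gamma p},\qquad h=u+\nu b(p)p_y=u-\nu\frac{\mu}{v}v_y .
\]
The function $h$ is the effective velocity of Bresch and Desjardins \cite{BD}. In the variables $(t,y)$, system \eqref{NS} gives
\begin{equation}\label{NSL}
v_t=u_y,\qquad u_t+p_y=\nu\Big(\frac\mu v u_y\Big)_y,\qquad h_t+p_y=0 .
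\end{equation}
By \eqref{regular} and \eqref{NSL}, $v-v_*\in C([0,T];H^1)$ and $u-u_*,\,h-u_*\in C([0,T];L^2)$, where $v_*=1/\rho_*$. Put
\[
V^\nu=(v,h),\quad V_*=(v_*,u_*),\quad p_*=\rho_*^\gamma,\quad \eta^L(v,h)=\frac{h^2}2+Q(v),\quad Q(v)=\frac{v^{1-\gamma}}{\gamma-1}.
\]
For a constant state $\bar V=(\bar v,\bar h)$ with pressure $\bar p$, \eqref{NSL} yields
\begin{equation}\label{local}
\partial_t\,\eta^L(V^\nu|\bar V)+\partial_y\big((p-\bar p)(u-\bar h)\big)=-D,\qquad D:=(h-u)p_y=\nu b(p)p_y^2 .
\end{equation}
With $\bar\rho=1/\bar v$, the two frames are related by
\begin{equation}\label{change}
\eta^L(V^\nu|\bar V)\,dy=\eta\big((\rho,\rho h)\,|\,(\bar\rho,\bar\rho\bar h)\big)\,dx,\qquad (h-u)^2dy=\nu^2|\partial_x\phi(\rho)|^2dx .
\end{equation}

\subsection{The $a$-contraction theory with shifts}
The relative entropy method of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna} extends to a shock if the shock is shifted \cite{Leger} and its two sides receive different weights \cite{KV0}. Chen, Krupa and Vasseur \cite{CKrV} combined this with front tracking. They control the distance from a weak solution to the \emph{set} of functions of small variation, with weights that contain the Glimm potential, and they conclude by uniqueness. This is also the strategy of \cite{CKV}, and it is ours. We write the weights in terms of approaching waves, as in \cite{BLY}.

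Our shock estimate follows the plan of Kang and Vasseur \cite{KV1,KV2}: work with $(v,h)$, use the pressure of the profile as independent variable, complete a square in $h$, and apply a nonlinear Poincar\'e inequality. The one-sided hypothesis, which lets each shock move in one direction only, comes from \cite{KV3}. From \cite{CKV} we take the measurement of waves by their pressure jump, the splitting of the viscosity near the vacuum followed by an integration by parts, and the use of truncated kinetic entropies to recover \eqref{entropy}.

\subsection{The simplifications}
There are four.

\begin{itemize}
\item[1.] \emph{We smooth the functional and leave the waves sharp.} The solution is compared only with step functions. The weighted relative entropy is additive in the fronts, and we average it over the position of each front. No superposition of viscous waves is formed. The viscous profile only serves to choose the averaging kernel of a shock. Rarefaction fronts need no shift.

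\item[2.] \emph{We replace the front tracking algorithm by an extremal argument.} Among the wave patterns that come close to $V^\nu$ as $\nu\to0$, we pick one with the least Glimm potential. Its fronts cannot collide. Thus only one pattern, independent of $\nu$, is ever evolved, and no estimate has to be uniform in the number or in the strength of its waves.

\item[3.] \emph{We prove the shock estimate without truncations.} One change of unknown treats small and large values together. The nonlinear Poincar\'e inequality is obtained in a few lines, in an explicit form.

\item[4.] \emph{We get compactness from the equations.} Closeness to a bounded set of $BV$ gives compactness in space, and \eqref{NS} gives equicontinuity in time.
\end{itemize}

\subsection{The uniform estimate and the inviscid limit}
Let $\mathcal S_r$ be the set of step functions on $\RR$ that have finitely many jumps, equal $V_*$ near $\pm\infty$, and have total variation at most $r$. In the next two statements we assume \eqref{hypmu}, and $U^\nu$ solves \eqref{NS} with initial values adapted to $U^0\in E^0$.

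\begin{theorem}\label{thm:uniform}
There are $C,\eps_0>0$, depending only on $\gamma,\mu,U_*$, such that if $\TV(U^0)\le\eps\le\eps_0$, then for every $T>0$
\[
\lim_{\nu\to0}\ \sup_{0\le t\le T}\ \inf_{\bar V\in\mathcal S_{C\eps}}\int_\RR\eta^L\big(V^\nu(t,y)|\bar V(y)\big)\,dy=0 .
\]
\end{theorem}

\begin{proposition}\label{prop:limit}
Let $\TV(U^0)\le\eps$ with $\eps$ small. Every sequence $\nu\to0$ has a subsequence along which $U^\nu$ converges in $L^q_\loc([0,\infty)\times\RR)$ to an entropic solution $U\in C([0,\infty);L^1_\loc)$ of \eqref{Euler}, with $U(0)=U^0$ and
\begin{equation}\label{BV}
\sup_{t\ge0}\big(\TV(U(t))+\|U(t)-U_*\|_{L^\infty}\big)\le C\eps .
\end{equation}
Here $C$ and the smallness of $\eps$ depend only on $\gamma,\mu,U_*$.
\end{proposition}

Section \ref{sec:main} deduces the main theorems from Proposition \ref{prop:limit}. Theorem \ref{thm:uniform} is proved in Sections \ref{sec:patterns} to \ref{sec:uniform}, and Proposition \ref{prop:limit} in Section \ref{sec:limit}.

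\section{Proof of the main theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{th1}}
Take $\eps$ so small that $C\eps\le\eps_*$ in \eqref{BV}. By Theorem \ref{thm:unique}, every limit given by Proposition \ref{prop:limit} is the small $BV$ solution $U$. So the whole family converges to $U$.\qed

\subsection{Proof of Theorem \ref{th2}}
Fix a compact set $\Omega\subset[0,\infty)\times\RR$. Each $U_n$ is a weak limit of solutions $U_n^\nu$ with initial values $U^\nu_{n,0}$ adapted to $U_n^0$. Choose $\nu_n\downarrow0$ fast enough. By \eqref{adapted} and \eqref{initial}, the sequence $U^{\nu_n}_{n,0}$ is then adapted to $U^0$. By the weak lower semicontinuity of the norm, we can also ensure that
\[
\|U_n-U\|_{L^q(\Omega)}\le\|U_n^{\nu_n}-U\|_{L^q(\Omega)}+1/n .
\]
The right-hand side tends to $0$ by Theorem \ref{th1}.\qed

\section{Construction of the wave patterns}\label{sec:patterns}

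Three parameters are used. The large constant $K$ is fixed by Proposition \ref{prop:shock}. Then $\eps_1\le K^{-2}$ is taken small. Both depend only on $\gamma,\mu,U_*$. The size $\delta\in(0,1)$ of the rarefaction fronts is arbitrary, and tends to $0$ after $\nu$.

\subsection{Waves}
Consider the $p$-system $v_t=h_y$, $h_t+p(v)_y=0$ near $V_*$. A wave of the family $i\in\{1,2\}$, with left state $V_l$ and right state $V_r$, is given the size $\sigma=(-1)^i(p_r-p_l)$. Shocks have $\sigma<0$ and rarefactions have $\sigma>0$. In both cases $|V_r-V_l|\le C|\sigma|$. We use two classical facts; see \cite{Glimm} and \cite[Chapter 5 and Lemma 7.2]{Bressan}.

First, any two states $V_l,V_r$ near $V_*$ are joined by a $1$-wave followed by a $2$-wave, with sizes satisfying $|\sigma^{(1)}|+|\sigma^{(2)}|\le C|V_r-V_l|$.

Second, call two waves \emph{approaching} if the left one belongs to the family $2$ and the right one to the family $1$, or if they belong to the same family and at least one is a shock. Suppose that $V_l$ and $V_r$ are joined by two approaching waves of sizes $\sigma',\sigma''$. Let $\bar\sigma^{(i)}$ be the sum of the sizes of those among the two that belong to the family $i$. Then
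\begin{equation}\label{Glimm}
|\sigma^{(1)}-\bar\sigma^{(1)}|+|\sigma^{(2)}-\bar\sigma^{(2)}|\le C_0|\sigma'\sigma''| .
\end{equation}

To \emph{resolve} the jump $(V_l,V_r)$ means to replace it by its $1$-wave and its $2$-wave, and then to cut each rarefaction of size $\sigma>\delta$ into $\lceil2\sigma/\delta\rceil$ rarefactions of equal size.

\subsection{Patterns and weights}
A \emph{pattern} $P$ is a list of states $V_0,\dots,V_n$, with $V_0=V_n=V_*$, and of families $i_1,\dots,i_n$, such that $V_{j-1}$ is joined to $V_j$ by an $i_j$-wave of size $\sigma_j\le\delta$. This wave is the front $j$. Zero sizes are allowed, and a pattern carries no positions. With $\kappa=2C_0$, set
\[
L=\sum_j|\sigma_j|,\qquad \cQ=\sum_{j<l\ \mathrm{approaching}}|\sigma_j\sigma_l|,\qquad
\cN=n+\frac4\delta\Big(\kappa\cQ+\sum_j\big(\sigma_j-\tfrac\delta2\big)^+\Big).
\]
The state $V_j=(v_j,h_j)$, whose pressure is $p_j$, receives the weight
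\[
a_j=1+K\Big(\kappa\cQ+\sum_{l\le j,\ i_l=2}\sigma_l^-+\sum_{l>j,\ i_l=1}\sigma_l^-\Big).
\]
From left to right, the weight drops by $K|\sigma_j|$ across a $1$-shock, rises by $K|\sigma_j|$ across a $2$-shock, and does not change across a rarefaction. For fixed families, all these quantities are continuous functions of the sizes.

We call $P$ \emph{small} if $L+\kappa\cQ\le\eps_1$. In that case
\[
|p_j-p_*|\le K^{-2},\qquad 1\le a_j\le1+1/K .
\]
If the fronts $j$ and $j+1$ are approaching, their \emph{interaction} is the pattern obtained by deleting $V_j$ and resolving $(V_{j-1},V_{j+1})$.

\begin{lemma}\label{lem:Glimm}
In an interaction of the fronts $j,j+1$ of a small pattern, $\cQ$ decreases by at least $\frac12|\sigma_j\sigma_{j+1}|$. The quantities $L+\kappa\cQ$ and $\cN$ do not increase, and neither do the weights of the states $V_l$, $l\ne j$.
\end{lemma}

\begin{proof}
Let $e=C_0|\sigma_j\sigma_{j+1}|$. Consider first the outgoing waves before they are cut. Let $\chi(\sigma)$ be one of the $1$-Lipschitz functions $|\sigma|$, $\sigma^-$, $(\sigma-\delta/2)^+$. Then $\chi(\sigma'+\sigma'')\le\chi(\sigma')+\chi(\sigma'')$ whenever one of the two sizes is negative. By \eqref{Glimm}, the sum of $\chi$ over the waves involved, in one family or in both, increases by at most $e$. The outgoing waves do not approach each other. Hence $\cQ$ changes by at most $-|\sigma_j\sigma_{j+1}|+Le\le-\frac12|\sigma_j\sigma_{j+1}|$, if $C_0\eps_1\le1/2$. So $\kappa\cQ$ drops by at least $e$, which gives the other claims.

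Cutting a rarefaction of size $\sigma>\delta$ does not change $L$, $\cQ$ or the weights. It adds at most $2\sigma/\delta$ fronts. The pieces have size at most $\delta/2$, so it also removes from $\cN$ the term $\frac4\delta(\sigma-\frac\delta2)\ge2\sigma/\delta$.
\end{proof}

\section{Weighted relative entropy}\label{sec:wrel}

In this section the constants may depend on $T$ and on the family $U^\nu_0$, but not on $\nu$.

\subsection{Uniform bounds}
Let $D_0=\nu\mu u_y^2/v$ be the dissipation of the energy.

\begin{lemma}\label{lem:bounds}
For small $\nu$, for $t\in[0,T]$, and for every bounded interval $I$,
\begin{gather}
\int_\RR\big(\eta^L(V^\nu|V_*)+(u-u_*)^2\big)dy+\int_0^T\!\!\int_\RR(D+D_0)\,dy\,dt\le C,\label{energy}\\
\nu^{C}\le v\le\nu^{-C},\label{poly}\\
\Big|\int_I(V^\nu-V_*)\,dy\Big|\le C .\label{primitive}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{local} and \eqref{NSL}, the integrals of $\eta^L(V^\nu|V_*)$ and of $\eta^L((v,u)|V_*)$ have the time derivatives $-\int D\,dy$ and $-\int D_0\,dy$. They are bounded at $t=0$ by \eqref{adapted}, \eqref{initial} and \eqref{change}. This proves \eqref{energy}.

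For \eqref{poly} we use the argument of Kanel' \cite{Kanel}. Since $\mu\ge C_1$, we have $\nu\|v_y/v\|_{L^2}\le C\|h-u\|_{L^2}\le C$. Hence
\[
\Big|\int_{v_*}^{v(t,y)}\sqrt{Q(r|v_*)}\,\frac{dr}{r}\Big|\le\big\|\sqrt{Q(v|v_*)}\big\|_{L^2}\|v_y/v\|_{L^2}\le\frac C\nu .
\]
The left-hand side grows like $v^{1/2}$ as $v\to\infty$, and like $v^{(1-\gamma)/2}$ as $v\to0$.

For \eqref{primitive}, let $I'$ be the Eulerian interval that corresponds to $I$ at time $t$. Test \eqref{NS} on $[0,t]$ with the function of $x$ that equals $1$ on $I'$ and decreases linearly to $0$ on the two adjacent unit intervals. We have
\[
|U^\nu|+\rho u^2+\rho^\gamma+\nu\mu|u_x|\le C\big(1+\eta(U^\nu|U_*)\big)+\nu\mu u_x^2,\qquad \nu\mu u_x^2\,dx=D_0\,dy ,
\]
and $U_0^\nu-U_*$ is bounded in $L^1$. So \eqref{energy} gives $|\int_{I'}(U^\nu-U_*)dx|\le C$. Now
\[
(v-v_*)\,dy=-v_*(\rho-\rho_*)\,dx,\qquad (u-u_*)\,dy=\big(\rho u-\rho_*u_*-u_*(\rho-\rho_*)\big)dx .
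\]
It remains to bound the integral over $I$ of $h-u=\nu B(p)_y$, where $B'=b$. Every unit interval contains a point where $Q(v|v_*)\le C$, hence where $|B(p)|\le C$. Since $\|h-u\|_{L^2}\le C$, it follows that $\nu|B(p)|\le C$ everywhere.
\end{proof}

\subsection{The functional}
For a small pattern $P$, put
\begin{equation}\label{EJ}
E_j=a_j\,\eta^L(V^\nu|V_j),\qquad J_j=a_j(p-p_j)(u-h_j).
\end{equation}
By \eqref{local}, $\partial_tE_j+\partial_yJ_j=-a_jD$. Given positions $X=(X_1\le\dots\le X_n)$, with $X_0=-\infty$ and $X_{n+1}=+\infty$, define
\[
F^\nu(t,P,X)=\sum_{j=0}^n\int_{X_j}^{X_{j+1}}E_j(t,y)\,dy .
\]

The entropy may concentrate, so even a short displacement of a front requires a sign. For $E=a\,\eta^L(V^\nu|\bar V)$ and $E'=a'\eta^L(V^\nu|\bar V')$, write
\[
E'\preceq E\qquad\text{if}\qquad a'\le a\ \text{ and }\ a'\bar p'\le a\bar p .
\]
This relation is transitive. Up to a constant, $E=a\,\eta^L(V^\nu)+a\bar p\,v-a\bar h\,h$, where $\eta^L$ and $v$ are positive. So $E'\preceq E$ implies $E'-E\le C(1+|h-u_*|)$. By \eqref{energy},
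\begin{equation}\label{cost}
E'\preceq E\quad\Longrightarrow\quad\int_I(E'-E)^+dy\le C\sqrt{|I|}\quad\text{for }|I|\le1 .
\end{equation}
In a small pattern,
\begin{equation}\label{order}
E_j\preceq E_{j-1}\ \text{ if }i_j=1,\qquad E_{j-1}\preceq E_j\ \text{ if }i_j=2 .
\end{equation}
Indeed, across a $1$-rarefaction the weight is constant and the pressure decreases. Across a $1$-shock the weight decreases, and $a_jp_j-a_{j-1}p_{j-1}=|\sigma_j|(a_j-Kp_{j-1})\le0$ for large $K$. The second family is symmetric.

\begin{lemma}\label{lem:collision}
Let $P'$ be the interaction of the fronts $j,j+1$ of a small pattern $P$. If $X_{j+1}-X_j\le1$, there are positions $X'$ such that
\[
F^\nu(t,P',X')\le F^\nu(t,P,X)+C\sqrt{X_{j+1}-X_j}.
\]
\end{lemma}

\begin{proof}
Place the outgoing $1$-fronts at $X_j$ and the outgoing $2$-fronts at $X_{j+1}$. Outside $(X_j,X_{j+1})$ the states are unchanged and, by Lemma \ref{lem:Glimm}, the weights have not increased. Inside, $E_j$ is replaced by the weighted entropy $E'$ of the new middle state. By \eqref{order} for $P'$ and Lemma \ref{lem:Glimm}, we have $E'\preceq E_{j-1}$ and $E'\preceq E_{j+1}$. The incoming fronts are approaching, so $i_j=2$ or $i_{j+1}=1$. In both cases \eqref{order} for $P$ gives $E'\preceq E_j$. We conclude by \eqref{cost}.
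\end{proof}

\begin{lemma}\label{lem:closed}
Let $P^k$ be small patterns with the same list of families, whose states converge to those of $P$. There are numbers $e_k\to0$ such that, for all small $\nu$, all $t\le T$ and all $X$,
\[
F^\nu(t,P^k,X)\le T+2\quad\Longrightarrow\quad F^\nu(t,P,X)\le F^\nu(t,P^k,X)+e_k .
\]
\end{lemma}

\begin{proof}
The ratios of the weights tend to $1$, and the two outer states are $V_*$. So it suffices to compare $\Lambda(V_j)$ with $\Lambda(V_j^k)\le T+2$, where $\Lambda(\bar V)=\int_I\eta^L(V^\nu|\bar V)dy$ and $I=(X_j,X_{j+1})$ is bounded. By \eqref{three},
\begin{equation}\label{expand}
\Lambda(\bar V)=\Lambda(V_*)+|I|\,\eta^L(V_*|\bar V)+\big(\nabla\eta^L(V_*)-\nabla\eta^L(\bar V)\big)\cdot\int_I(V^\nu-V_*)\,dy .
\end{equation}
With \eqref{primitive}, this gives
\[
\Lambda(V_j)-\Lambda(V_j^k)\le C|V_j-V_j^k|+|I|\big(\eta^L(V_*|V_j)-\eta^L(V_*|V_j^k)\big).
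\]
If $V_j=V_*$, the last term is nonpositive. If $V_j\ne V_*$, then \eqref{expand} with $\bar V=V_j^k$ bounds $|I|$ uniformly for large $k$, and the last term tends to $0$ uniformly.
\end{proof}

\section{Estimates for shocks}\label{sec:shock}

\subsection{A nonlinear Poincar\'e inequality}
For functions of $\zeta\in(0,1)$, we write $\av{\cdot}$ for the integral and $\|\cdot\|_r$ for the $L^r$ norm. Inequality \eqref{NP} below is an explicit version of the nonlinear Poincar\'e inequality of \cite{KV1}.

\begin{lemma}\label{lem:Poincare}
Let $W$ be bounded and locally absolutely continuous on $(0,1)$. Suppose that $\cD=\av{\zeta(1-\zeta)W_\zeta^2}$ is finite, and put $N=\av{W^2+2W}$. Then
\begin{gather}
\|W\|_4^2\le\|W\|_2^2+2\|W\|_2\sqrt{\cD},\label{L4}\\
\Big\langle W^2+\frac23W^3\Big\rangle\le\frac{N^2}3-\frac{1+N}3\|W\|_2^2+\frac{2\sqrt2}3\sqrt{1+N}\;\cD .\label{NP}
\end{gather}
\end{lemma}

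\begin{proof}
We use two classical inequalities:
\begin{equation}\label{two}
\|\varphi-\av\varphi\|_2\le\big\langle\sqrt{\zeta(1-\zeta)}\,|\varphi_\zeta|\big\rangle,\qquad
\|\varphi-\av\varphi\|_2^2\le\tfrac12\av{\zeta(1-\zeta)\varphi_\zeta^2}.
\end{equation}
The first is Minkowski's inequality applied to $\varphi(\zeta)-\av\varphi=\int_0^1\varphi_\zeta(r)(\mathbf 1_{\zeta>r}-1+r)\,dr$. For the second, write the left-hand side as $\iint_{\zeta<\zeta'}(\varphi(\zeta')-\varphi(\zeta))^2$, bound the integrand by $(\zeta'-\zeta)\int_\zeta^{\zeta'}\varphi_\zeta^2$, and use Fubini's theorem.

The first inequality with $\varphi=W^2$ gives \eqref{L4}. Now let $Z=1+W$. Applying the first inequality to $Z^2$ and the second to $Z$, we get
\[
\av{Z^3}-\av{Z^2}\av Z\le\|Z^2-\av{Z^2}\|_2\,\|Z-\av Z\|_2\le\sqrt2\,\|Z\|_2\,\cD .
\]
This is \eqref{NP}, because
\[
W^2+\tfrac23W^3=\tfrac23Z^3-Z^2+\tfrac13,\qquad\av{Z^2}=1+N,\qquad\av Z=1+\tfrac12\big(N-\|W\|_2^2\big).\qedhere
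\]
\end{proof}

What matters below is that $2\sqrt2/3<1$.

\subsection{Decomposition of the viscosity}
By \eqref{hypmu}, $B_0=\sup_{p\ge p_*/2}b(p)$ is finite. Let $b_1=\min(b,B_0)$ and $b_2=b-b_1$, and extend $b_1$ by $B_0$ to $p\le0$. With $\beta=1-\alpha/\gamma\in[0,1]$,
\begin{equation}\label{split}
b_1(p)\simeq(1+p^+)^{-\beta},\qquad 0\le b_2(p)\le\frac Cp\,\mathbf 1_{p<p_*/2}.
\end{equation}
Here $\simeq$ means that the ratio is bounded above and below. In this section the constants in $C$, $O(\cdot)$ and $\simeq$ depend only on $\gamma,\mu,\rho_*$. In particular, they do not depend on $K$.

\subsection{The main estimate}
The next statement is a functional inequality at viscosity $\nu=1$. No equation is assumed.

\begin{proposition}\label{prop:shock}
The following holds for all large $K$. Let $(V_-,V_+)$ be a $1$-shock with speed $-c$ and pressure jump $s=p_+-p_->0$. Let $a_\pm$ be weights, and assume that
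\[
|p_\pm-p_*|\le K^{-2},\qquad 1\le a_+<a_-=a_++Ks\le1+1/K .
\]
Then there is a bounded, exponentially decaying probability density $m$ on $\RR$ with the following property. Let $V=(v,h)$ satisfy $v>0$, $v,1/v\in L^\infty$, $v_y\in L^2$ and $h-u_*\in L^2$. Put $u=h-b(p)p_y$, define $E_\pm,J_\pm$ as in \eqref{EJ}, and let $a(y)=a_--Ks\int_{-\infty}^ym$. If
\[
Y:=\int_\RR m\,(E_--E_+)\,dy\le\frac sK ,
\]
then
\begin{equation}\label{shockineq}
\int_\RR m\,(J_+-J_-)\,dy\le\int_\RR a\,b(p)p_y^2\,dy+2c\,Y^+ .
\end{equation}
\end{proposition}

\begin{proof}
Since $2Y^+=Y+|Y|$, we have to show that $\cR\le c|Y|$, where
\[
\cR=\int_\RR m\big((J_++cE_+)-(J_-+cE_-)\big)dy-\int_\RR a\,b(p)p_y^2\,dy .
\]

\noindent{\bf Step 1: the kernel.}
Let $\sv(r)=r^{-1/\gamma}$, so that $v=\sv(p)$. The Rankine--Hugoniot conditions read $h_+-h_-=-s/c$ and $v_+-v_-=-s/c^2$. Note that $s\le2K^{-2}$. Set
\[
g(r)=c\big(v_--\sv(r)\big)-\frac{r-p_-}c,\qquad k=c\,\sv''(p_*).
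\]
Then $c\simeq k\simeq1$, $g(p_\pm)=0$, and $g''=-c\,\sv''=-k+O(K^{-2})$ on $[p_-,p_+]$. The pressure $\tilde p$ of the viscous profile solves
\[
b(\tilde p)\tilde p_y=g(\tilde p),\qquad \tilde p(0)=\tfrac12(p_-+p_+).
\]
The map $\zeta=(\tilde p-p_-)/s$ is an increasing bijection from $\RR$ to $(0,1)$, and
\begin{equation}\label{profile}
g(\tilde p)=\frac k2s^2\zeta(1-\zeta)\big(1+O(K^{-2})\big),\qquad|g'(\tilde p)|\le Cs,\qquad\zeta_y\le Cs,\qquad|\zeta_{yy}|\le Cs\,\zeta_y .
\end{equation}
We regard functions of $y$ as functions of $\zeta$, so that $\av\varphi=\int\varphi\,\zeta_y\,dy$. Define
\[
\frac1a=\frac{1-\zeta}{a_-}+\frac\zeta{a_+},\qquad\omega=\frac{a^2}{a_-a_+}=1+O(1/K),\qquad m=\omega\,\zeta_y .
\]
The function $\theta=a\zeta/a_+$ increases from $0$ to $1$ and has derivative $m$. It satisfies $a=(1-\theta)a_-+\theta a_+$ and $a\tilde p=(1-\theta)a_-p_-+\theta a_+p_+$. So $m$ is a probability density, it decays exponentially, and
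\begin{equation}\label{kernel}
a_y=(a_+-a_-)m=-Ks\,m,\qquad(a\tilde p)_y=(a_+p_+-a_-p_-)m,\qquad|m_y|\le Cs\,m .
\end{equation}

\noindent{\bf Step 2: formulas for $Y$ and $\cR$.}
For $r\in[p_-,p_+]$ let $\bar h(r)=h_--(r-p_-)/c$ and $\bar V(r)=(\sv(r),\bar h(r))$. Then $\bar V(p_\pm)=V_\pm$. In the rest of the proof we write
\[
(\tilde v,\tilde h)=\bar V(\tilde p),\qquad w=p-\tilde p,\qquad\eta=\eta^L(V|\bar V(\tilde p)).
\]
If $\Phi(y,r)=\Phi_0(y)+\Phi_1(y)r+\Phi_2(r)$, then
\[
\int_\RR m\big(a_+\Phi(y,p_+)-a_-\Phi(y,p_-)\big)dy=\int_\RR\big(a_y\Phi+a\tilde p_y\Phi_r\big)(y,\tilde p)\,dy .
\]
For $\Phi_0$ and $\Phi_1$ this is \eqref{kernel}. For $\Phi_2$ both sides equal $a_+\Phi_2(p_+)-a_-\Phi_2(p_-)$. The functions
\[
\eta^L(V|\bar V(r))\qquad\text{and}\qquad(p-r)(u-\bar h(r))+c\,\eta^L(V|\bar V(r))
\]
have this form. At $r=\tilde p$, their $r$-derivatives are respectively
\[
v-\tilde v+\frac{h-\tilde h}c\qquad\text{and}\qquad b(p)p_y+\frac wc+c(v-\tilde v)=b(p)p_y+c\,\sv(p|\tilde p)-g'(\tilde p)w .
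\]
We insert them, and integrate the term $-aw\,g(\tilde p)_y$ by parts. The result is
\begin{equation}\label{YR}
Y=\frac s{c^2K}\av\cA,\qquad\cR=\frac s{K^2}\big(\av\cB-\cP\big),
\end{equation}
where
\begin{align*}
\cA&=c^2K^2\omega\,\eta-Ka\big(c^2(v-\tilde v)+c(h-\tilde h)\big),\\
\cB&=-K^3\omega\big(w(h-\tilde h)+c\,\eta\big)+K^2ac\,\sv(p|\tilde p),\\
\cP&=\frac{K^2}s\int_\RR(aw)_y\big(b(p)p_y-b(\tilde p)\tilde p_y\big)dy .
\end{align*}
Since $|v-\tilde v|+|h-\tilde h|\le C(\sqrt\eta+\eta)$, we have $\cA\ge\frac14c^2K^2\eta-C$ for large $K$. The hypothesis on $Y$ says that $\av\cA\le c^2$. Therefore
\begin{equation}\label{small}
K^2\av\eta\le C .
\end{equation}

\noindent{\bf Step 3: a change of unknown.}
Define $f$ on $[-p_+,\infty)$ by
\[
f(0)=0,\qquad f'(w)=\min_{p_-\le r\le p_+}\sqrt{\frac{b_1(r+w)}{b(r)}} .
\]
Set $W=Kf(w)$, and let $\cD$ and $N$ be as in Lemma \ref{lem:Poincare}. The function $W$ is bounded, and $\cD$ is finite because $w_y\in L^2$. By \eqref{split},
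\begin{equation}\label{fsize}
f(w)^2\simeq w^2(1+|w|)^{-\beta}\simeq b_1(p)\,w^2 .
\end{equation}
We call $\{|w|\le p_*/4\}$ the near set, and its complement the far set. Put
\[
G=K^2\Big(h-\tilde h+\frac wc\Big)^2\ \text{ on the near set},\qquad G=K^2\eta\ \text{ on the far set}.
\]
We claim that the following hold everywhere:
\begin{align}
|\cA-W^2-2W|&\le C\Big(G+\sqrt G\,(1+|W|)+\frac{|W|+|W|^3}K\Big),\label{ptA}\\
\cB+\frac{cK}4G&\le\frac k2\Big(W^2+\frac23W^3\Big)+\frac CK(W^2+W^4),\label{ptB}\\
\cB+\frac{cK}4G&\le C\big(1+K\sqrt\eta\,\big)W^2,\label{ptC}\\
\min(W^2,K^2)&\le CK^2\eta .\label{ptD}
\end{align}

On the near set $f'(w)=1+O(|w|)$, since $b_1=b$ is Lipschitz in the range concerned. Thus $Kw=W+O(W^2/K)$ and $|W|\simeq K|w|\le CK\min(1,\sqrt\eta)$, which gives \eqref{ptD}. From $Q(v|\tilde v)=-\int_0^wr\,\sv'(\tilde p+r)\,dr$ we get the identity
\[
w(h-\tilde h)+c\,\eta=\frac{cG}{2K^2}+\int_0^wr\,g'(\tilde p+r)\,dr .
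\]
Taylor's formula, \eqref{profile}, and $c^2\sv'(\tilde p)=-1-cg'(\tilde p)$ give
\begin{align*}
\int_0^wr\,g'(\tilde p+r)\,dr&=-\tfrac k3w^3+O(K^{-2}w^2+w^4),&
c\,\sv(p|\tilde p)&=\tfrac k2w^2+O(K^{-2}w^2+|w|^3),\\
c^2(v-\tilde v)&=-w+O(K^{-2}|w|+w^2),&
c^2Q(v|\tilde v)&=\tfrac12w^2+O(K^{-2}w^2+|w|^3).
\end{align*}
The first line proves \eqref{ptB}, and \eqref{ptC} follows from it and the bound on $|W|$. The second line, together with $cK(h-\tilde h)=-Kw+O(\sqrt G)$, proves \eqref{ptA}.

On the far set, the convexity of $Q$ and \eqref{fsize} with $\beta\le1$ give
\[
1+v+|h-\tilde h|\le C\eta,\qquad K\le C|W|,\qquad K^2|w|\le CW^2 .
\]
The first bound gives \eqref{ptD} and $|\cA|\le CG$. The second gives $W^2+|W|\le C|W|^3/K$, and \eqref{ptA} follows. Since $\sv(p|\tilde p)\le C(\eta+|w|)$ and $K|h-\tilde h|\le\sqrt{2G}$, we also have, for large $K$,
\[
\cB\le-\frac{cK}2G+C(1+\sqrt G)W^2 .
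\]
This proves \eqref{ptC}. It also proves \eqref{ptB}, by Young's inequality and $W^2+|W|^3\le CW^4/K$.

\vskip0.1cm
\noindent{\bf Step 4: the parabolic term.}
We show that
\begin{equation}\label{parabolic}
\cP\ge\frac k2\Big(1-\frac CK\Big)\cD-\frac CK\|W\|_2^2-C\av G .
\end{equation}
Write $b(p)=b_1+b_2$. The part of the integrand without $b_2$ is
\[
(aw)_y\big(b_1p_y-b(\tilde p)\tilde p_y\big)=a\big(\sqrt{b_1}\,w_y+e_1\big)\big(\sqrt{b_1}\,w_y+e_2\big),
\]
where
\[
e_1=\frac{a_y}a\sqrt{b_1}\,w,\qquad e_2=\frac{b_1-b(\tilde p)}{\sqrt{b_1}}\,\tilde p_y .
\]
We have $|b_1-b(\tilde p)|\le C|w|/(1+|w|)\le Cb_1|w|$. So \eqref{kernel} and \eqref{fsize} give $|e_1|+|e_2|\le Cs\,\zeta_y|W|$. By the definition of $f$, $K^2b_1w_y^2\ge b(\tilde p)W_y^2$. By Young's inequality, this part contributes to $\cP$ at least
\[
\frac{1-1/K}s\int_\RR b(\tilde p)W_y^2\,dy-CK^3s\int_\RR\zeta_y^2W^2dy
\ \ge\ \frac{1-1/K}{s^2}\av{g(\tilde p)W_\zeta^2}-CK^3s^2\|W\|_2^2 .
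\]
By \eqref{profile} and $s\le2K^{-2}$, this gives the first two terms of \eqref{parabolic}.

By \eqref{kernel}, the remaining part of the integrand is
\[
(aw)_y\,b_2\,p_y=a\,b_2\,p_y^2+m\,\Xi(p)_y,\qquad\Xi(p)=\int_p^{p_*/2}(Ks\,r+a_+p_+-a_-p_-)\,b_2(r)\,dr .
\]
The first term is nonnegative. By \eqref{split}, $|\Xi(p)|\le CKs\,(\log(p_*/2p))^+$. This vanishes on the near set and is at most $CKs\,\eta$ on the far set. So $K^2|\Xi(p)|\le CG$. An integration by parts and $|m_y|\le Cs\,m$ give $\frac{K^2}s|\int m\,\Xi(p)_y\,dy|\le C\av G$. This proves \eqref{parabolic}.

\vskip0.1cm
\noindent{\bf Step 5: conclusion.}
Suppose that $\cR>c|Y|$. By \eqref{YR} and \eqref{parabolic}, for large $K$,
\begin{equation}\label{contra}
\frac Kc|\av\cA|+\frac{cK}8\av G+\frac k2\Big(1-\frac CK\Big)\cD<\Big\langle\cB+\frac{cK}4G\Big\rangle+\frac CK\|W\|_2^2 .
\end{equation}
By \eqref{ptC} and \eqref{small}, the right-hand side is at most $C\|W\|_4^2$. For $1\le R\le K$, let $W_R=(|W|-R)^+$. By \eqref{ptD} and \eqref{small}, $W_R$ vanishes outside a set of measure $C/R^2$. So $\|W_R\|_2\le CR^{-1/2}\|W_R\|_4$. For large $R$, inequality \eqref{L4} applied to $W_R$ then gives $\|W_R\|_4^2\le C\cD/R$. Hence
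\[
\|W\|_4^2\le2R^2+C\cD/R .
\]
Fix $R$, independently of $K$, so large that the last term is absorbed by the left-hand side of \eqref{contra}. We obtain
\[
K|\av\cA|+K\av G+\cD+\|W\|_4\le C .
\]
Now \eqref{L4} gives $\|W\|_4^4\le C\|W\|_2^2$, and \eqref{ptA} gives
\begin{equation}\label{N}
N^2\le C\Big(|\av\cA|+\av G+\frac1K\|W\|_2^2\Big)\le\frac CK .
\end{equation}
For large $K$ we thus have $|N|\le1/20$, and \eqref{NP} yields
\[
\Big\langle W^2+\frac23W^3\Big\rangle\le\frac{N^2}3-\frac14\|W\|_2^2+0.97\,\cD .
\]
By \eqref{ptB} and \eqref{N}, the right-hand side of \eqref{contra} is therefore at most
\[
C\big(|\av\cA|+\av G\big)+\frac k2\,0.97\,\cD-\Big(\frac k8-\frac CK\Big)\|W\|_2^2 .
\]
For large $K$ this contradicts \eqref{contra}.
\end{proof}

\section{Construction of the shifts}\label{sec:shifts}

We now move the fronts of one fixed pattern until the first collision. In this section $C$, and the quantities $o(1)$ that vanish as $\nu\to0$, may depend on the pattern, on $T$ and on the family $U_0^\nu$. They do not depend on times or positions.

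\begin{proposition}\label{prop:move}
Let $P$ be a small pattern with no front of size zero. For small $\nu$, for all $0\le t_0\le t_*\le T$ and all positions $X$, there are $t_1\in[t_0,t_*]$ and positions $X'$ such that
\[
F^\nu(t_1,P,X')\le F^\nu(t_0,P,X)+\delta(t_1-t_0)+o(1).
\]
Moreover, either $t_1=t_*$, or $X'_{j+1}-X'_j\le6\sqrt\nu$ for two adjacent approaching fronts.
\end{proposition}

\begin{proof}
Let $\ell=\sqrt\nu$. We may assume that $X_{j+1}-X_j>6\ell$ for all adjacent approaching fronts, since otherwise $t_1=t_0$ and $X'=X$ will do. To each front we attach a probability density $m_j$ supported in $[-\ell,\ell]$, and a trajectory $Z_j(t)$ with
\[
Z_j(t_0)=X_j+(-1)^{i_j}\ell,\qquad(-1)^{i_j}\dot Z_j\ge0 .
\]
Let $\theta_j$ be the primitive of $m_j$ that vanishes at $-\infty$. Both $m_j$ and $\theta_j$ are evaluated at $y-Z_j(t)$. We call $[Z_j-\ell,Z_j+\ell]$ the layer of the front $j$, and we set
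\[
\cI_j=\int_\RR m_j\big(J_j-J_{j-1}-\dot Z_j(E_j-E_{j-1})\big)dy .
\]

\noindent{\bf Step 1: rarefactions.}
Take $m_j(y)=\ell^{-1}(1-|y|/\ell)^+$ and the constant speed
\[
\dot Z_j=\lambda_j:=\frac{p_j-p_{j-1}}{h_j-h_{j-1}} .
\]
Along a rarefaction curve of the family $i$, the derivative $dp/dh$ is the characteristic speed $(-1)^i\sqrt{-p'(v)}$. Both this speed and $h$ increase from left to right. So $h_j>h_{j-1}$, and $\lambda_j$ is the characteristic speed at some state $V^\circ$ of the curve between $V_{j-1}$ and $V_j$.

With this speed, $h$ cancels in the function
\[
\Theta(V):=\Big[(p-\bar p)(h-\bar h)-\lambda_j\,\eta^L(V|\bar V)\Big]_{\bar V=V_{j-1}}^{\bar V=V_j}=-(h_j-h_{j-1})\big(p(v)+\lambda_j^2v\big)+\text{const}.
\]
So $\Theta$ is concave and is maximal at $V^\circ$, where each term of its definition is $O(\sigma_j^2)$. Since $a_j=a_{j-1}$ and $u-h=-\nu b(p)p_y$,
\[
\cI_j=a_j\int_\RR m_j\,\Theta(V^\nu)\,dy+a_j(p_j-p_{j-1})\,\nu\int_\RR m_j(b_1+b_2)\,p_y\,dy .
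\]
As $b_1$ is bounded, its contribution is at most $C\sqrt\nu\,\|m_j\|_{L^2}\|D\|_{L^1}^{1/2}\le C\nu^{1/4}\|D\|_{L^1}^{1/2}$. After an integration by parts, \eqref{split} and \eqref{poly} bound the contribution of $b_2$ by $C\nu\ell^{-1}|\log\nu|$. Hence
\begin{equation}\label{Irare}
\cI_j\le C_*\sigma_j^2+o(1)\big(1+\|D(t)\|_{L^1}\big),
\end{equation}
where $C_*$ depends only on $\gamma$ and $U_*$. We require $C_*\eps_1\le1$.

\vskip0.1cm
\noindent{\bf Step 2: shocks.}
By the symmetry $(y,u,h)\mapsto(-y,-u,-h)$, it suffices to treat a $1$-shock. Let $m$ be given by Proposition \ref{prop:shock}, with $s=|\sigma_j|$, and let $\hat m(y)=\nu^{-1}m(y/\nu)$. By scaling, the proposition holds at viscosity $\nu$ with the kernel $\hat m$ and the dissipation $D$. Let $m_j$ be the restriction of $\hat m$ to $[-\ell,\ell]$, normalized to have mass $1$. Since $\ell/\nu=\nu^{-1/2}$, the difference $m_j-\hat m$ is smaller than every power of $\nu$ in $L^1\cap L^\infty$. Put
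\[
Y_j=\int_\RR m_j(E_{j-1}-E_j)\,dy,\qquad
\mathcal G_j=\int_{|y-Z_j|<\ell}\big(a_{j-1}+\theta_j(a_j-a_{j-1})\big)D\,dy .
\]
We claim that there is a constant $M$ such that, for all $t$ and all values of $Z_j$,
\begin{equation}\label{flux}
\int_\RR m_j(J_j-J_{j-1})\,dy\le\mathcal G_j+\nu^{-M}Y_j^++o(1)\big(1+\|D(t)\|_{L^1}\big).
\end{equation}
To see this, modify $V^\nu(t)$ outside the layer: extend $v$ by its values at the two endpoints, and $h$ by $u_*$. The new function has no dissipation outside the layer. By \eqref{energy} and \eqref{poly}, its entropies and fluxes \eqref{EJ} are bounded by $\nu^{-C}$ in $L^1+L^\infty$. So replacing $m_j$ by $\hat m$ changes $Y_j$, the left-hand side of \eqref{flux}, and the weight in $\mathcal G_j$ by $o(1)$. If $Y_j\le s/(2K)$, then \eqref{flux} follows from \eqref{shockineq}. If $Y_j>s/(2K)$, then \eqref{flux} holds for large $M$ because its left-hand side is at most $\nu^{-C}$.

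Let $Z_j$ be a solution of $\dot Z_j=-\nu^{-2M-1}Y_j^+$. For fixed $\nu$ the right-hand side is a bounded continuous function of $(t,Z_j)$. So a solution exists on $[t_0,T]$ by Peano's theorem. Since $\nu^{-M}Y_j^++\dot Z_jY_j\le\nu/4$, we obtain
\begin{equation}\label{Ishock}
\cI_j\le\mathcal G_j+o(1)\big(1+\|D(t)\|_{L^1}\big).
\end{equation}

\noindent{\bf Step 3: summation.}
Let $t_1$ be the first time at which $Z_{j+1}-Z_j=4\ell$ for two adjacent approaching fronts, or $t_1=t_*$ if this does not happen earlier. Adjacent fronts that are not approaching are of two kinds. For a $1$-front followed by a $2$-front, the gap $Z_{j+1}-Z_j$ is initially at least $2\ell$ and does not decrease. For two rarefactions of the same family, the gap is initially nonnegative and $\lambda_j\le\lambda_{j+1}$. So on $[t_0,t_1]$ the $Z_j$ remain ordered, and the layer of a shock overlaps no other layer.

Consider the smoothed functional and its weight,
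\[
\bar F(t)=\int_\RR\Big(E_0+\sum_{j=1}^n\theta_j(E_j-E_{j-1})\Big)dy,\qquad a=a_0+\sum_{j=1}^n\theta_j(a_j-a_{j-1}).
\]
The weight varies only in the layers of the shocks. So $a\ge1$, and the sum of the $\mathcal G_j$ is at most $\int aD\,dy$. From $\partial_tE_j+\partial_yJ_j=-a_jD$, \eqref{Irare} and \eqref{Ishock},
\[
\bar F'(t)=\sum_{j=1}^n\cI_j-\int_\RR aD\,dy\le C_*L\,\delta+o(1)\big(1+\|D(t)\|_{L^1}\big).
\]
By \eqref{energy}, $\bar F(t_1)\le\bar F(t_0)+\delta(t_1-t_0)+o(1)$.

Finally, let $X_j'=Z_j(t_1)+(-1)^{i_j}\ell$. These positions are ordered and satisfy the stated alternative. The functional $F^\nu$ is given by the same formula as $\bar F$, with $\mathbf 1_{y>X_j}$ in place of $\theta_j$. For a $1$-front, the differences $\theta_j-\mathbf 1_{y>X_j}$ at time $t_0$, and $\mathbf 1_{y>X_j'}-\theta_j$ at time $t_1$, take values in $[0,1]$ and vanish outside the layer. For a $2$-front they take values in $[-1,0]$. By \eqref{order} and \eqref{cost},
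\[
\bar F(t_0)\le F^\nu(t_0,P,X)+C\sqrt\ell,\qquad F^\nu(t_1,P,X')\le\bar F(t_1)+C\sqrt\ell .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:uniform}}\label{sec:uniform}

Fix a sequence $\nu\to0$, times $T_\nu\in[0,T]$, and $\delta\in(0,1)$. It suffices to show that
\begin{equation}\label{goal}
\liminf_{\nu\to0}\ \inf_{\bar V\in\mathcal S_{C\eps}}\int_\RR\eta^L\big(V^\nu(T_\nu)|\bar V\big)dy\le\delta(1+T).
\end{equation}
We call a small pattern $P$ \emph{reachable} if, along this sequence,
\[
\liminf_{\nu\to0}\ \inf_{0\le t\le T_\nu}\ \inf_X\ \big(F^\nu(t,P,X)-\delta t\big)\le\delta .
\]

\subsection{An initial pattern}
Choose a step function $\bar U^0$, equal to $U_*$ near $\pm\infty$, such that $\TV(\bar U^0)\le\eps$ and $\int\eta(U^0|\bar U^0)dx\le\delta/4$. Write its values in the variables $(1/\rho,u)$ and resolve each jump. This gives a pattern $P^0$ with $L+\kappa\cQ\le C\eps$, which is small if $\eps_0$ is small. Place all the fronts that come from one jump at the mass coordinate of that jump at time $0$. The weights are at most $2$. So \eqref{change} gives
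\[
F^\nu(0,P^0,X)\le4\int_\RR\eta(U_0^\nu|\bar U^0)\,dx+2\nu^2\int_\RR|\partial_x\phi(\rho_0^\nu)|^2dx .
\]
By \eqref{adapted} and \eqref{initial}, $P^0$ is reachable.

\subsection{An extremal pattern}
Let $\mathscr P$ be the set of reachable patterns for which $L+\kappa\cQ$ and $\cN$ are not larger than for $P^0$. These patterns have at most $\cN(P^0)$ fronts. So every sequence in $\mathscr P$ has a subsequence with a fixed list of families and convergent states. By Lemma \ref{lem:closed} the limit is reachable, and so it belongs to $\mathscr P$. Hence $\cQ$ attains its minimum over $\mathscr P$ at some pattern $P$. Deleting a front of size zero does not change $F^\nu$, $L$ or $\cQ$, and it lowers $\cN$. We may thus assume that $P$ has no such front.

\subsection{Conclusion}
Along a subsequence there are $t_0^\nu\le T_\nu$ and $X^\nu$ with $F^\nu(t_0^\nu,P,X^\nu)\le\delta+\delta t_0^\nu+o(1)$. Proposition \ref{prop:move}, with $t_*=T_\nu$, gives $t_1^\nu\le T_\nu$ and positions $\hat X^\nu$ such that
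\begin{equation}\label{last}
F^\nu(t_1^\nu,P,\hat X^\nu)\le\delta+\delta t_1^\nu+o(1).
\end{equation}
Suppose that $t_1^\nu<T_\nu$ for infinitely many $\nu$. Along a further subsequence, one fixed pair of adjacent approaching fronts then satisfies $\hat X^\nu_{j+1}-\hat X^\nu_j\le6\sqrt\nu$. By \eqref{last} and Lemma \ref{lem:collision}, their interaction $P'$ is reachable. By Lemma \ref{lem:Glimm}, $P'\in\mathscr P$ and $\cQ(P')<\cQ(P)$. This is impossible.

So $t_1^\nu=T_\nu$ for all small $\nu$ in the subsequence. The step function defined by $P$ and $\hat X^\nu$ belongs to $\mathcal S_{C\eps}$, and the weights are at least $1$. Therefore \eqref{last} implies \eqref{goal}.\qed

\section{From Lagrange to Euler: the inviscid limit}\label{sec:limit}

We prove Proposition \ref{prop:limit}. We return to the variables $(t,x)$ and set $H^\nu=(\rho^\nu,\rho^\nu h^\nu)$. By \eqref{NSL},
\begin{equation}\label{Heq}
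\rho^\nu_t+(\rho^\nu u^\nu)_x=0,\qquad(\rho^\nu h^\nu)_t+\big(\rho^\nu u^\nu h^\nu+(\rho^\nu)^\gamma\big)_x=0 .
\end{equation}

\subsection{Compactness}
The total variation does not depend on the space coordinate. By Theorem \ref{thm:uniform} and \eqref{change}, there are step functions $\bar U_\nu(t)$ which satisfy \eqref{BV} and
\begin{equation}\label{close}
\sup_{t\le T}\int_\RR\eta\big(H^\nu(t)|\bar U_\nu(t)\big)dx\to0\qquad\text{for every }T .
\end{equation}
By \eqref{coercive}, $H^\nu(t)-\bar U_\nu(t)\to0$ in $L^1_\loc$, locally uniformly in $t$.

By \eqref{energy}, $H^\nu$ and the fluxes in \eqref{Heq} are bounded in $L^\infty(0,T;L^1_\loc)$. By the Arzel\`a--Ascoli theorem, a subsequence of $H^\nu(t)$ converges in the sense of distributions, locally uniformly in $t$, to a limit $U(t)=(\rho,\rho u)(t)$ that is weakly continuous in $t$. Then so does $\bar U_\nu(t)$. By Helly's theorem the $\bar U_\nu(t)$ lie in a fixed compact subset of $L^1_\loc$, on which the distributional and the strong topologies agree. Hence $\bar U_\nu(t)$ and $H^\nu(t)$ converge to $U(t)$ in $L^1_\loc$, locally uniformly in $t$. The limit belongs to $C([0,\infty);L^1_\loc)$ and satisfies \eqref{BV}. By \eqref{adapted} and \eqref{change}, $U(0)=U^0$.

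By \eqref{three} and \eqref{close}, $\eta(H^\nu|U)\to0$ in $L^1_\loc([0,\infty)\times\RR)$. So $\rho^\nu\to\rho$ and $h^\nu\to u$ locally in measure, and the functions
\[
e^\nu=1+(\rho^\nu)^\gamma+\rho^\nu(h^\nu)^2
\]
are locally equi-integrable. On the set where $(\rho^\nu)^\gamma\ge p_*/2$ we have $(h^\nu-u^\nu)^2\le B_0\nu D$. Since $\rho$ is close to $\rho_*$, the measure of the complement tends to zero locally. By \eqref{energy}, $u^\nu\to u$ locally in measure.

Finally, $\rho^\nu(u^\nu)^2$ is bounded in $L^1_\loc$. By H\"older's inequality,
\begin{equation}\label{equi}
\big(\rho^\nu(u^\nu)^2\big)^r(e^\nu)^{1-r}\quad\text{is locally equi-integrable for }0\le r<1 .
\end{equation}
With $r=q/2$, Vitali's theorem gives $U^\nu\to U$ in $L^q_\loc$. With $r=0$ and $r=1/2$, it lets us pass to the limit in \eqref{Heq}. So $U$ is a weak solution of \eqref{Euler}.

\subsection{The entropy inequality}
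The flux of the energy is not covered by \eqref{equi}. We use instead kinetic entropies \cite{LPT} that agree with the energy on the range of $U$. Let
\[
\vartheta=\frac{\gamma-1}2,\qquad z(v)=\frac{\sqrt\gamma}\vartheta v^{-\vartheta},\qquad c(v)=-z'(v)=\sqrt{-p'(v)} .
\]
Let $\pi$ be the probability measure on $(-1,1)$ with density proportional to $(1-r^2)^{(1-\vartheta)/(2\vartheta)}$. The exponent exceeds $-1/2$, so this density is in $L^2$. For $\psi\in C^2(\RR)$, put
\[
S(v,u)=\int\psi(u+zr)\,d\pi(r),\qquad\Gamma(v,u)=c\int r\,\psi(u+zr)\,d\pi(r).
\]
Then $\Gamma_u=-S_v$. An integration by parts gives $z\int(1-r^2)\psi'\,d\pi=\frac{1+\vartheta}\vartheta\int r\psi\,d\pi$, and hence $\Gamma_v=p'(v)S_u$. For $\psi(\xi)=\xi^2/2$ we find $S=u^2/2+Q(v)$ and $\Gamma=pu$, because $\int r^2d\pi=\vartheta/\gamma$.

For small $\tau>0$, choose $\psi(0)=\psi'(0)=0$ and
\[
\psi''(\xi)=\min\big(1,(2-\tau\log|\xi|)^+\big).
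\]
This $\psi$ is convex and Lipschitz, and equals $\xi^2/2$ for $|\xi|\le e^{1/\tau}$. So $S_{uu}\ge0$. Moreover, since $\pi$ is even,
\[
|S_{uv}|\le c\int_0^1|\psi''(u+zr)-\psi''(u-zr)|\,d\pi(r)\le\tau c\int_0^1\bigg|\log\Big|\frac{u/z+r}{u/z-r}\Big|\bigg|\,d\pi(r)\le C\tau c .
\]
The last constant depends only on $\gamma$, because the logarithm is bounded in $L^2(0,1)$ uniformly in $u/z$.

We evaluate $S$ at the effective velocity and $\Gamma$ at the physical one. Omitting the superscript $\nu$, \eqref{NSL} gives
\[
\partial_tS(v,h)+\partial_y\Gamma(v,u)=\big(S_v(v,h)-S_v(v,u)\big)u_y-\big(S_u(v,h)-S_u(v,u)\big)p_y .
\]
The last product is nonnegative, since $S_{uu}\ge0$ and $(h-u)p_y\ge0$. The first is at most $C\tau c\,|h-u||u_y|=C\tau\sqrt{DD_0}$. In the Eulerian frame this reads
\[
\partial_t\big(\rho S(v,h)\big)+\partial_x\big(\rho u\,S(v,h)+\Gamma(v,u)\big)\le C\tau\rho\sqrt{DD_0}.
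\]
By \eqref{energy}, the integral of the right-hand side over $[0,T]\times\RR$ is at most $C\tau$. Since $\psi$ is Lipschitz and $\int r\,d\pi=0$,
\[
|S(v,h)|\le C_\tau(|h|+z),\qquad|\Gamma(v,u)|\le C_\tau\,cz ,
\]
where $cz$ and $\rho z^2$ are constant multiples of $\rho^\gamma$. So \eqref{equi} allows us to let $\nu\to0$ on the left-hand side. For small $\tau$ the limit is the left-hand side of \eqref{entropy}, because $U$ satisfies \eqref{BV}. Letting $\tau\to0$ proves \eqref{entropy}, and completes the proof of Proposition \ref{prop:limit}.\qed

\begin{thebibliography}{99}

\bibitem{BB} S. Bianchini and A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, \emph{Ann. of Math.} 161 (2005), 223--342.

\bibitem{BD} D. Bresch and B. Desjardins, Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, \emph{Comm. Math. Phys.} 238 (2003), 211--223.

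\bibitem{Bressan} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.

\bibitem{BDL} A. Bressan and C. De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\bibitem{BG} A. Bressan and G. Guerra, Unique solutions to hyperbolic conservation laws with a strictly convex entropy, \emph{J. Differential Equations} 387 (2024).

\bibitem{BLY} A. Bressan, T.-P. Liu and T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 149 (1999), 1--22.

\bibitem{CKV} G. Chen, M.-J. Kang and A. F. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.

\bibitem{CKrV} G. Chen, S. G. Krupa and A. F. Vasseur, Uniqueness and weak-BV stability for $2\times2$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 246 (2022), 299--332.

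\bibitem{CP} G.-Q. Chen and M. Perepelitsa, Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow, \emph{Comm. Pure Appl. Math.} 63 (2010), 1469--1504.

\bibitem{Dafermos} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} 70 (1979), 167--179.

\bibitem{DiPerna} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} 28 (1979), 137--188.

\bibitem{Glimm} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965), 697--715.

\bibitem{Kanel} Ya. I. Kanel', On a model system of equations of one-dimensional gas motion, \emph{Differ. Uravn.} 4 (1968), 721--734.

\bibitem{KV0} M.-J. Kang and A. F. Vasseur, Criteria on contractions for entropic discontinuities of systems of conservation laws, \emph{Arch. Ration. Mech. Anal.} 222 (2016), 343--391.

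\bibitem{KV1} M.-J. Kang and A. F. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, \emph{J. Eur. Math. Soc.} 23 (2021), 585--638.

\bibitem{KV2} M.-J. Kang and A. F. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems, \emph{Invent. Math.} 224 (2021), 55--146.

\bibitem{KV3} M.-J. Kang and A. F. Vasseur, Well-posedness of the Riemann problem with two shocks for the isentropic Euler system in a class of vanishing physical viscosity limits, \emph{J. Differential Equations} 338 (2022), 128--226.

\bibitem{Leger} N. Leger, $L^2$ stability estimates for shock solutions of scalar conservation laws using the relative entropy method, \emph{Arch. Ration. Mech. Anal.} 199 (2011), 761--778.

\bibitem{LWW} L.-A. Li, D. Wang and Y. Wang, Vanishing viscosity limit to two interacting shocks from the same family for the compressible Navier--Stokes equations, arXiv:2608.06173.

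\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, Kinetic formulation of the isentropic gas dynamics and $p$-systems, \emph{Comm. Math. Phys.} 163 (1994), 415--431.

\bibitem{MV} A. Mellet and A. Vasseur, Existence and uniqueness of global strong solutions for one-dimensional compressible Navier--Stokes equations, \emph{SIAM J. Math. Anal.} 39 (2008), 1344--1365.

\bibitem{MeV} J. Meng and A. F. Vasseur, Weak-BV stability and inviscid limits for barotropic flows with outflow boundary conditions, arXiv:2610.07574.

\bibitem{ZZ} L. Zhang and H. Zhao, Stability of viscous shock waves of the compressible Navier--Stokes system with large initial perturbations, arXiv:2611.29329.

\end{thebibliography}

\end{document}
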